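# Optimal Fault-Tolerant Distance Preservers for Every Number of Failures

Claude

*Autonomous unpublished manuscript*

## Abstract

An $f$-fault-tolerant distance preserver is a subgraph that keeps all distances from $\sigma$ given sources exact after any $f$ failures. Parter (2015) showed that unweighted $n$-vertex graphs can require $\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ edges. Matching upper bounds were known only for $f\le2$. For $f\ge3$ the best upper bound was $O(\sigma^{1/2^f}n^{2-1/2^f})$.

We prove that Parter's bound is tight, up to a constant factor, for every fixed $f$. The result holds for directed and undirected graphs and for edge and vertex failures. Every inclusion-minimal preserver meets the bound. We also determine the optimal size for bounded integer edge lengths. Together with a new restoration lemma, this improves the best known bounds for fault-tolerant subset preservers, $+2$ and $+4$ additive spanners, and exact distance labels, for all $f\ge3$.

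## 1. Introduction

Let $G=(V,E)$ be a simple graph, directed or undirected, with $n\ge2$ vertices and edge lengths in $\{1,\dots,W\}$. The unweighted case is $W=1$. Let $S\subseteq V$ be a set of $\sigma\ge1$ sources, and let $f\ge1$.

An *element* is a vertex or an edge. A *failure set* consists of at most $f$ elements. One may allow only edges to fail, only vertices, or both. Theorems 1 and 2 hold in each of these models.

A spanning subgraph $H\subseteq G$ is an *$f$-fault-tolerant ($f$-FT) $S\times V$ preserver* if
$$d_{H-F}(s,v)=d_{G-F}(s,v)$$
for every failure set $F$ and all surviving $s\in S$ and $v\in V$. In unweighted graphs these subgraphs are also called *FT-BFS structures*.

### Previous results

The following bounds were known for unweighted graphs and fixed $f$.

* For $f=1$, Parter and Peleg [10] proved the tight bound $\Theta(\sigma^{1/2}n^{3/2})$.
* Parter [9] proved the lower bound $\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$ for all $f$. She matched it for one source and two edge failures in undirected graphs. Gupta and Khan [7] extended the upper bound for $f=2$ to multiple sources.
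* For $f\ge3$, the best upper bound was $O(\sigma^{1/2^f}n^{2-1/2^f})$, due to Bodwin, Grandoni, Parter and Vassilevska Williams [3] and to Bodwin and Parter [4].

Parter and Petruschka [11] call closing this gap "a major open problem in the field". They obtain the exponent $2-1/(f+1)$ in a more restricted model, where the failure set is one class of a fixed coloring.

Preservers are also a main application of *restoration lemmas* [1, 4, 5], which split a replacement path into pieces that need fewer failures. Bodwin and Wang [5] showed that a split into two pieces can in general save only one failure. They noted that this may close a promising route to sparser preservers and spanners.

### New results

**Theorem 1.** Every inclusion-minimal $f$-FT $S\times V$ preserver has at most
$$(f+1)^{O(f)}\cdot\sigma^{\frac1{f+1}}\,W^{\frac f{f+1}}\,n^{2-\frac1{f+1}}$$
edges. For every fixed $f$, the minimum of this bound and $n^2$ is worst-case optimal up to a constant factor, for all $n$, $\sigma$ and $W$.

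In particular, the worst-case size of an optimal single-source FT-BFS structure is $\Theta_f(n^{2-1/(f+1)})$. For three failures the upper bound drops from $n^{15/8}$ to $n^{7/4}$. The single-source unweighted bound is $o(n^2)$ for $f$ up to $c\sqrt{\log n/\log\log n}$, with $c>0$ an absolute constant. Earlier bounds required $f=O(\log\log n)$.

A minimal preserver is found by deleting redundant edges one at a time. This takes $n^{O(f)}$ time, which is polynomial for fixed $f$ but slower than the construction in [3].

The method also gives a bound that is nearly linear in the distances. The elementary branching argument gives $O_f(\sigma nD^f)$ in this setting.

**Theorem 2.** Suppose that every finite distance $d_{G-F}(s,v)$, with $s\in S$ and $F$ a failure set, is at most $D$, where $D\ge1$. Then every inclusion-minimal $f$-FT $S\times V$ preserver has $O_f(\sigma nD\log^{3f+1}(2D))$ edges.

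**Theorem 3.** For fixed $f$, undirected unweighted graphs admit the following structures tolerating $f$ edge failures. The $+2$ spanner can also be made to tolerate vertex failures.

| Structure | Previous bound for $f\ge3$ | New bound |
|---|---|---|
| $S\times S$ preserver (edges) | $O(\sigma^{1/2^{f-1}}n^{2-1/2^{f-1}})$ [4] | $O(\sigma^{1/f}n^{2-1/f})$ |
| Exact distance labels (bits) | $O(n^{2-1/2^{f-1}}\log n)$ [4] | $O(n^{2-1/f}\log n)$ |
| $+2$ spanner (edges) | $\tilde O(n^{2-1/(2^f+1)})$ [3] | $O(n^{2-1/(f+2)})$ |
| $+4$ spanner (edges) | $O(n^{2-1/(2^{f-1}+1)})$ [4] | $O(n^{2-1/(f+1)})$ |

These structures are defined in Section 8. We do not claim that the bounds of Theorem 3 are tight.

### Overview

Take $W=\sigma=1$. As in earlier work, we bound the number of necessary edges entering one vertex $t$. Each such edge comes with a path and a failure set that force it. We read these paths backwards from $t$ and *mark* their failures one at a time, passing to a smaller family at each step.

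Suppose $N$ paths remain. We maintain that they have disjoint prefixes, so a typical prefix has length $O(n/N)$. Each prefix also has a private shortcut that saves about $g$ units of length.

When two paths meet, either one reveals an unmarked failure of the other, or their arrival times differ by at least $g$. This implies that only $O(n/(Ng))$ paths can meet without revealing a new failure.

We gather the paths into bundles of size about $h=2,4,8,\dots$, and stop when many new failures are revealed. Making the shortcuts private again divides $N$ by about $h$. If $g$ stayed equal to $1$, the ratio $n/N$ could be squared at each step, which would reproduce the exponent $2^f$.

However, the bundles of the preceding scale had well-spaced arrival times. They therefore supply shortcuts that save about $gh$. So $Ng$ is essentially conserved, and each step costs at most the same factor $n/N_0$, where $N_0$ is the initial number of paths. This leads to $N_0\lesssim(n/N_0)^f$.

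The upper bounds in Theorems 1 and 2 use only two outside facts. One is the minimax theorem. The other is a consequence of Turán's theorem:

**(T)** A digraph with maximum out-degree at most $\Delta$ has an independent set containing at least a $1/(2\Delta+1)$ fraction of its nodes.

## 2. Guarded families

Throughout, $k=f+1\ge2$. A walk *meets* a set of elements if one of its vertices or edges belongs to that set. We write $P[a,b]$ for a subpath of $P$.

For a simple path $P_u$ starting at $t$ and an element $e$ of $P_u$, let $r_u(e)$ be the length of the shortest prefix of $P_u$ that contains $e$.

**Definition.** A *guarded family* with root $t$ is a set of *members* $u$. Each member has a simple path $P_u$ from $t$ to a vertex of $S\setminus\{t\}$ and a set $F_u$ of at most $k$ elements, such that:

* **(G1)** The first edges of the paths are distinct. The first edge of $P_u$ belongs to $F_u$, and no other element of $P_u$ does. In particular $t\notin F_u$.
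* **(G2)** If $e\ne t$ is an element of $P_u$, then every walk from $t$ that contains $e$ and has length at most $r_u(e)$ meets $F_u$.

**Lemma 4.** Let $H$ be an inclusion-minimal $f$-FT $S\times V$ preserver. Each edge of $H$ can be charged to an endpoint so that the edges charged to any vertex $t$ are the first edges of a guarded family with root $t$ in the reverse of $H$. Each path in this family has length $d_{G-F}(s,t)$ for some source $s$ and failure set $F$.

*Proof.* Let $e\in E(H)$. By minimality there are a failure set $F$, a source $s$ and a vertex $v$ with
$$d_{H-F-e}(s,v)>d_{H-F}(s,v).$$
Take a shortest $s$–$v$ path in $H-F$. It uses $e$. Let $t$ be the vertex it reaches on traversing $e$, and let $P$ be its prefix up to $t$. Every $s$–$t$ walk in $H-F-e$ is longer than $P$, since otherwise it could replace $P$.

Charge $e$ to $t$. Its member $u$ has the reverse of $P$ as its path, and $F_u=F\cup\{e\}$. Property (G1) and the claim about lengths are immediate.

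Suppose (G2) fails for a vertex $z\neq t$ of $P_u$. Follow the offending walk to $z$ and then follow $P_u[z,s]$. The result avoids $F_u$ and is no longer than $P$, a contradiction. For an edge of $P_u$, apply the vertex case to its later endpoint on $P_u$. ∎

It remains to bound the size of a guarded family. Fix one for Sections 3–6.

## 3. Systems and clean bundles

**Definition.** Let $i$ and $g$ be positive integers. An *$(i,g)$-system* is a nonempty set $A$ of members, together with the following data for each $u\in A$:

* an *anchor* vertex $x_u\ne t$ on $P_u$, for which we write $a_u=r_u(x_u)$;
* a set $M_u\subseteq F_u$ of exactly $i$ *marked* elements;
* a subgraph $B_u$, called the *support*.

These data must satisfy three conditions.

* **(S1)** $B_u$ contains $P_u[t,x_u]$. It also contains a $t$–$x_u$ walk $R_u$ of length at most $a_u-g+1$.
* **(S2)** Each element of $M_u$ lies on a walk from $t$ in $B_u$ of length at most $a_u$.
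* **(S3)** $B_y$ contains no element of $F_u$, for all distinct $u,y\in A$.

The *tail* of $u$ is the part of $P_u$ from $x_u$ onward, including $x_u$. A nonempty subset of a system is again a system. No $(k+1,g)$-system exists, since $|F_u|\le k$.

**Lemma 5.** A guarded family with $N\ge1$ members contains a $(1,1)$-system with at least $N/(2k)$ members, in which only first edges are marked.

*Proof.* Let $x_u$ be the second vertex of $P_u$, let $B_u=P_u[t,x_u]$, and mark the first edge. Then (S1) and (S2) hold. The supports are disjoint apart from $t$, so each $F_u$ meets at most $k-1$ supports other than $B_u$. Apply (T) to obtain (S3). ∎

**Lemma 6.** In an $(i,g)$-system with $N$ members, the following hold.

1. The prefixes $P_u[t,x_u]$ are disjoint apart from $t$. Moreover $g\le a_u$ for all $u$, and $Ng\le\sum_u a_u\le nW$.
2. If $y\ne u$ and $P_y$ contains an element $e\in M_u$, then $a_y<r_y(e)<a_u$.

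*Proof.* (1) Suppose the prefixes of $u$ and $y$ share a vertex $v\ne t$, with $r_y(v)\le r_u(v)$. By (G2), $P_y[t,v]\subseteq B_y$ meets $F_u$, contradicting (S3). So the prefixes have fewer than $n$ edges in total, and $\sum_u a_u\le nW$. The walk $R_u$ has length at least $1$, so $g\le a_u$.

(2) By (S3), $e$ is not on $P_y[t,x_y]$. Hence $r_y(e)>a_y$. By (S2), some walk from $t$ in $B_u$ contains $e$ and has length at most $a_u$. This walk avoids $F_y$ by (S3). So by (G2) for $y$, its length exceeds $r_y(e)$. ∎

Part 2 is the key asymmetry: the marked elements of $u$ can block only paths whose anchors come strictly earlier.

**Definition.** A *bundle at $v$* is a set of members of the system whose tails all contain the vertex $v$. For distinct members $u,y$ of such a bundle, we say that $y$ *exposes* $u$ if there exist

* a vertex $z$ on both $P_u[x_u,v]$ and $P_y[x_y,v]$, and
* a $t$–$z$ walk in $B_y\cup P_y[t,v]$, of length at most $r_u(z)$, that meets $F_u\setminus M_u$.

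The bundle is *clean* if no member exposes another.

**Lemma 7.** Let $C$ be a nonempty clean bundle at $v$ in an $(i,g)$-system.

1. If $u,y\in C$ are distinct and a vertex $z$ lies on both $P_u[x_u,v]$ and $P_y[x_y,v]$, then $|r_u(z)-r_y(z)|\ge g$.
2. If $a_u\le T$ for all $u\in C$, then $|C|\le 2kT/g$.
3. If only first edges are marked, then $|C|=1$.

*Proof.* (1) Assume $a_u\le a_y$. Consider the walk $R_y$ followed by $P_y[x_y,z]$. Its length is at most $r_y(z)-g+1$. It avoids $M_u$, by (S3) and Lemma 6(2).

If its length were at most $r_u(z)$, it would meet $F_u$ by (G2), and so $y$ would expose $u$. Hence $r_y(z)-g+1>r_u(z)$. Since lengths are integers, $r_y(z)\ge r_u(z)+g$.

(2) and (3). Choose $u\in C$ with $r_u(v)$ maximum. For every other $y\in C$, the path $P_y[t,v]$ meets $F_u$ by (G2). Since $C$ is clean, it meets $M_u$. The first edge of $P_u$ lies on no other path of the family, so this proves (3).

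For $e\in M_u$, let $C_e$ be the set of $y\in C\setminus\{u\}$ such that $e$ lies on $P_y[t,v]$. Let $z=e$ if $e$ is a vertex, and otherwise let $z$ be a fixed endpoint of $e$. For each $y\in C_e$, Lemma 6 shows that $z$ lies on $P_y[x_y,v]$ and that
$$g\le a_y\le r_y(z)\le r_y(e)<a_u\le T.$$
By (1), the numbers $r_y(z)$ for $y\in C_e$ differ pairwise by at least $g$. So $|C_e|\le T/g$, and $|C|\le1+kT/g\le2kT/g$. ∎

## 4. Forming bundles with low congestion

We next cut the tails so that they end at few vertices, while no element lies on too many of them. The minimax step below is the "stable lottery" argument of Cheng, Jiang, Munagala and Wang [6] from committee selection. The passage to a single set is in the spirit of [8].

**Lemma 8.** Let $A$ be a set of at most $N$ members of a system. Let $0<\varepsilon<1$ and $h\ge1$ satisfy $\sigma\le\varepsilon N/h$. After discarding at most $\varepsilon N$ members of $A$, we can choose a vertex $v_u$ on the tail of each remaining member $u$ so that:

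1. at most $2\varepsilon N/h$ distinct vertices are chosen;
2. each element other than $t$ lies on at most $6kh/\varepsilon^2$ of the paths $P_u[t,v_u]$.

*Proof.* Let $m=\lfloor\varepsilon N/h\rfloor$. Consider sets $Z$ consisting of $S$ and at most $m$ further vertices. Every tail meets $Z$, because it ends in $S$. Say that a vertex $x$ *precedes $Z$ for $u$* if $x$ lies on the tail of $u$ strictly before the first vertex of $Z$ on that tail.

Consider the zero-sum game in which one player picks $Z$ and the other picks $x$. The second player receives the number of $u\in A$ for which $x$ precedes $Z$.

Given any distribution for $x$, draw independent samples $\xi_0,\dots,\xi_m$ from it. Put $x=\xi_0$ and $Z=S\cup\{\xi_1,\dots,\xi_m\}$. For a fixed $u$, at most one sample lies on the tail strictly before all other samples on that tail. By symmetry, $x$ precedes $Z$ for $u$ with probability at most $1/(m+1)$. So the value of the game is at most $N/(m+1)\le h/\varepsilon$.

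By the minimax theorem there is a distribution on $Z$ such that
$$\sum_{u\in A}\pi_u(x)\le h/\varepsilon\quad\text{for every vertex }x,\qquad\text{where }\pi_u(x)=\Pr[x\text{ precedes }Z\text{ for }u].$$

Call $x$ *early for $u$* if $\pi_u(x)>\varepsilon$. Each vertex is early for at most $K:=h/\varepsilon^2$ members, and $K\ge1$.

Along the tail of $u$, the function $\pi_u$ is nonincreasing and ends at $0$. With probability at least $1-\varepsilon$, the first non-early vertex of the tail does not precede $Z$. In that event, all vertices that precede $Z$ for $u$ are early for $u$.

Fix a set $Z$ for which this last property fails for at most $\varepsilon N$ members, and discard those members. Let $v_u$ be the first vertex of $Z$ on the tail of $u$. Since $|Z|\le\sigma+m$, part 1 holds.

For part 2, call an element *interior* for $u$ if it lies on $P_u[t,v_u]$ and differs from $t$ and $v_u$.

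A vertex is interior for at most $K+1\le2K$ members. Indeed, at most $K$ of these have it on their tail, and by Lemma 6(1) at most one has it before its anchor. An edge incident to $t$ lies on at most one path. Any other edge of $P_u[t,v_u]$ has an endpoint that is interior for $u$. So every element is interior for at most $4K$ members.

Finally, fix $v\in Z$ and consider the members $y$ with $v_y=v$, if there are any. Let $u$ be one of them with $r_u(v)$ maximum. By (G2), each $P_y[t,v]$ meets $F_u$. By (G1), $F_u$ contains neither $t$ nor $v$, so it contains an element that is interior for $y$. There are therefore at most $4kK$ such members.

In total, each element other than $t$ lies on at most $4K+4kK\le6kK$ of the paths. ∎

## 5. Marking one more failure

**Proposition 9.** Let $A$ be an $(i,g)$-system with $N$ members. Let $\Lambda\ge2$ be a power of two such that every clean bundle has at most $\Lambda$ members. Let $0<\delta\le1/2$, and put $\beta=\delta^3/(80000k^2)$.

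If $N\ge10\sigma\Lambda/\delta$, then for some power of two $h\in[2,\Lambda]$ there is an $(i+1,g')$-system with $N'$ members such that
$$g'=\frac{gh}{2}\qquad\text{and}\qquad N'g'\ge\beta\left(\frac h\Lambda\right)^{3\delta}Ng.$$

*Proof.* For $h=1,2,4,\dots,\Lambda$, put
$$\varepsilon_h=\frac\delta{10}\left(\frac h\Lambda\right)^\delta,\qquad L_h=\frac{6kh}{\varepsilon_h^2}.$$
We use three properties of these numbers.

* $\sum_h\varepsilon_h<1/5$, because $1-2^{-\delta}\ge\delta/2$.
* $L_h$ is nondecreasing in $h$, because $\delta\le1/2$.
* $\varepsilon_hN/h\ge\delta N/(10\Lambda)\ge\sigma$, so Lemma 8 applies with parameters $N,\varepsilon_h,h$.

**The invariant.** We construct sets $A=A_1\supseteq A_2\supseteq A_4\supseteq\cdots$. Each $u\in A_h$ has a *helper* $p_h(u)\in A$ and a vertex $w_h(u)$ lying on the tails of both $u$ and its helper. We require the following.

* **(I1)** The map $p_h$ is injective.
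* **(I2)** With $p=p_h(u)$ and $w=w_h(u)$, we have $r_p(w)\le r_u(w)-(h-1)g$.
* **(I3)** As $u$ ranges over $A_h$, each element other than $t$ lies on at most $L_h$ of the paths $P_u[t,w_h(u)]$, and on at most $L_h$ of the paths $P_{p_h(u)}[t,w_h(u)]$.

For $h=1$, take $p_1(u)=u$ and $w_1(u)=x_u$. Lemma 6(1) gives (I3).

**Round $h$, for $h=2,4,\dots,\Lambda$.** Apply Lemma 8 to $A_{h/2}$ with parameters $N,\varepsilon_h,h$. Group the remaining members into bundles according to their vertex $v_u$.

Choose a maximal collection of disjoint ordered pairs $(u,y)$ such that $u$ and $y$ lie in the same bundle and $y$ exposes $u$. If there are at least $\varepsilon_hN$ pairs, **stop**.

Otherwise, discard all paired members. By maximality, what remains of each bundle is clean. Sort the remaining members of the bundle at $v$ in increasing order of $r_u(v)$. By Lemma 7(1), consecutive values differ by at least $g$.

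Discard the first $h$ members of each bundle, or the whole bundle if it has fewer. Let $A_h$ be the set of survivors. For $u\in A_h$, let $w_h(u)=v_u$, and let $p_h(u)$ be the member $h$ places before $u$ in the sorted bundle. Then (I1) and (I2) hold, and (I3) follows from (I1) and Lemma 8(2).

**The process stops.** A round that does not stop discards at most
$$\varepsilon_hN+2\varepsilon_hN+h\cdot\frac{2\varepsilon_hN}h=5\varepsilon_hN$$
members. If no round stopped, fewer than $N$ members would be discarded in total, so $A_\Lambda$ would be nonempty. But clean bundles have at most $\Lambda$ members, so round $\Lambda$ would discard everything. Hence some round $h$ stops.

**The new system.** Let $U$ be the set of first coordinates of the pairs chosen in that round, so $|U|\ge\varepsilon_hN$. For a pair $(u,y)$, write
$$v=v_u=v_y,\qquad p=p_{h/2}(u),\qquad w=w_{h/2}(u).$$
Let $e\in F_u\setminus M_u$ be an element on the walk by which $y$ exposes $u$.

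Define the new anchor $x'_u$ to be the later of $v$ and $w$ on $P_u$, and write $a'_u=r_u(x'_u)$. Put $M'_u=M_u\cup\{e\}$ and
$$B'_u=B_u\cup B_y\cup B_p\cup P_u[t,v]\cup P_y[t,v]\cup P_u[t,w]\cup P_p[t,w].$$

*Condition (S1).* The subgraph $B'_u$ contains $P_u[t,x'_u]$. It also contains the concatenation of $R_p$, $P_p[x_p,w]$ and $P_u[w,x'_u]$. By (I2), this walk has length at most
$$\bigl(r_p(w)-g+1\bigr)+\bigl(a'_u-r_u(w)\bigr)\le a'_u-\frac{gh}2+1.$$

*Condition (S2).* The previously marked elements keep their walks, since $a'_u\ge a_u$. The exposing walk contains $e$, lies in $B'_u$, and has length at most $r_u(v)\le a'_u$.

*Condition (S3).* Fix $u^*\in U$. We count the members $u\in U\setminus\{u^*\}$ for which $B'_u$ meets $F_{u^*}$.

By the old condition (S3), $B_u\cup B_y\cup B_p$ can meet $F_{u^*}$ only if $u^*\in\{u,y,p\}$. Since the pairs are disjoint, this forces $p=u^*$. By (I1), this happens for at most one $u$.

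Each element of $F_{u^*}$ lies on $P_u[t,v]\cup P_y[t,v]$ for at most $L_h$ pairs, by Lemma 8(2). It lies on $P_u[t,w]\cup P_p[t,w]$ for at most $2L_{h/2}\le2L_h$ pairs, by (I3).

The count is therefore at most $1+3kL_h$. By (T), condition (S3) holds on a subset of $U$ of size
$$N'\ge\frac{\varepsilon_hN}{3+6kL_h}\ge\frac{\varepsilon_h^3N}{40k^2h}.$$
Multiplying by $g'=gh/2$ gives
$$N'g'\ge\frac{\varepsilon_h^3}{80k^2}Ng=\beta\left(\frac h\Lambda\right)^{3\delta}Ng.\qquad∎$$

## 6. The upper bounds

By Lemma 6(1), an $(i,g)$-system with $N$ members has *density* $\rho:=Ng/(nW)\le1$.

**Lemma 10.** Let $\delta=1/(3k)$, and let $\beta$ be as in Proposition 9. Put
$$C_j=480k^2\bigl(4k(2/\beta)^k\bigr)^j.$$
For $0\le j\le k-1$, every $(k-j,g)$-system with $N$ members and density $\rho$ satisfies
$$N\rho^{j+1}\le C_j\sigma.$$

*Proof.* We use induction on $j$. By Lemma 6(1), at least half of the members have $a_u\le2nW/N$. Restrict the system to these $N_0\ge N/2$ members.

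By Lemma 7(2), its clean bundles have at most $4k/\rho$ members. Let $\Lambda$ be the power of two with $4k/\rho\le\Lambda<8k/\rho$.

If $N_0<10\sigma\Lambda/\delta=30k\sigma\Lambda$, then $N\rho\le480k^2\sigma$. The claim follows because $\rho\le1$.

Otherwise, Proposition 9 gives a $(k-j+1,gh/2)$-system. This is impossible when $j=0$, which settles the base case. For $j\ge1$, the size $N'$ and density $\rho'$ of the new system satisfy
$$\rho'\ge\frac\beta2\left(\frac h\Lambda\right)^{1/k}\rho,\qquad N'=\frac{2N}h\cdot\frac{\rho'}\rho.$$
Using $j+1\le k$ and $h\le\Lambda<8k/\rho$, we obtain
$$N'(\rho')^j\ \ge\ \frac{2N}h\left(\frac\beta2\right)^{j+1}\left(\frac h\Lambda\right)^{(j+1)/k}\rho^j\ \ge\ \frac2\Lambda\left(\frac\beta2\right)^kN\rho^j\ \ge\ \frac{(\beta/2)^k}{4k}\,N\rho^{j+1}.$$
The left side is at most $C_{j-1}\sigma$ by induction, which proves the claim. ∎

**Proof of the upper bound in Theorem 1.** Consider a guarded family with $N\ge1$ members. Lemma 5 gives a $(1,1)$-system with $N_1\ge N/(2k)$ members. By Lemma 7(3), its clean bundles have at most one member.

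Apply Proposition 9 with $\Lambda=2$ and $\delta=1/2$. Either $N_1<40\sigma$, or there is a $(2,1)$-system with $N_2=\Omega(N/k^3)$ members.

In the second case, Lemma 10 with $j=k-2$ gives
$$N_2^{\,k}\le C_{k-2}\,\sigma\,(nW)^{k-1},\qquad\text{where }C_{k-2}=k^{O(k^2)}.$$
Since $\sigma\le n$, both cases yield
$$N\le k^{O(k)}\sigma^{1/k}(nW)^{1-1/k}.$$
Sum this bound over the $n$ roots in Lemma 4. ∎

**Proof of Theorem 2.** By Lemma 4, all paths in the guarded family have length at most $D$. In any $(i,g)$-system, Lemma 7(2) therefore lets us take a power of two $\Lambda$ with $2kD/g\le\Lambda<4kD/g$.

Take $\delta=1/\log_2(4kD)$, so that $(h/\Lambda)^{3\delta}\ge1/8$. By Proposition 9, either $Ng<40k\sigma D/\delta$, or there is an $(i+1,g')$-system with $N'g'\ge\beta Ng/8$.

Start from the system of Lemma 5 and iterate. The second alternative can occur at most $f$ times. So the guarded family has at most
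$$2k\,(8/\beta)^f\cdot40k\sigma D/\delta=O_f\bigl(\sigma D\log^{3f+1}(2D)\bigr)$$
members. Sum over the roots. ∎

## 7. The lower bound

For $W=1$, the lower bound in Theorem 1 is Parter's [9]. We adapt her recursive construction to general $W$.

Fix an integer $q\ge1$, and let $T_0$ be a single vertex. To build the rooted tree $T_i$, take a path $z_1,\dots,z_q$ of unit edges, rooted at $z_1$. Join each $z_j$ to the root of its own copy of $T_{i-1}$ by a path of total length
$$\ell_j=1+(q-j)(q^{i-1}+1)\le2q^i,$$
using $\lceil\ell_j/W\rceil$ edges. The root of the $j$th copy then has depth $q+(q-j)q^{i-1}$.

Induction on $i$ gives three facts.

* The $q^i$ leaves of $T_i$, from left to right, have consecutive decreasing integer depths.
* For every leaf, at most $i$ failures separate all shallower leaves from the root while keeping that leaf connected. At each level where the leaf lies in copy $j<q$, fail the edge $z_jz_{j+1}$, or fail the vertex $z_{j+1}$.
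* The number of vertices $n_i$ satisfies $n_i\le qn_{i-1}+q+2q^{i+1}/W$. Hence $n_f\le q^f(1+f+2fq/W)$.

Set
$$q=\left\lfloor\frac1{2+6f}\min\left\{(n/\sigma)^{1/f},\ (nW/\sigma)^{1/(f+1)}\right\}\right\rfloor.$$
If $q=0$, then $\sigma=\Omega_f(n)$. In that case the complete graph with unit lengths already requires $\Omega_f(n^2)$ edges.

Otherwise, take $\sigma$ copies of $T_f$ and let their roots be the sources. The copies use at most $n/2$ vertices. Let $X$ be the set of remaining vertices, and join every leaf to every vertex of $X$ by a unit edge. In the directed case, orient the tree edges away from the roots and the other edges into $X$.

Fix a leaf $\lambda$ in the tree of a source $s$, and fix $x\in X$. Apply the failures associated with $\lambda$. Every surviving $s$–$x$ path first leaves the tree of $s$ at $\lambda$ or at a deeper leaf. So the unique shortest such path uses the edge $\lambda x$.

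Every preserver therefore has at least
$$\frac{\sigma q^fn}2=\Omega_f\left(\min\left\{n^2,\ \sigma^{\frac1{f+1}}W^{\frac f{f+1}}n^{2-\frac1{f+1}}\right\}\right)$$
edges. This completes the proof of Theorem 1. ∎

## 8. A restoration lemma and the applications

In this section, graphs are undirected and unweighted. The structures in Theorem 3 must satisfy the following requirements for every failure set $F$.

* An *$S\times S$ preserver* is a subgraph $H$ with $d_{H-F}(s,t)=d_{G-F}(s,t)$ for all $s,t\in S$.
* A *$+c$ spanner* is a subgraph $H$ with $d_{H-F}(s,t)\le d_{G-F}(s,t)+c$ for all surviving $s,t$.
* *Exact distance labels*, as in [4], allow $d_{G-F}(s,t)$ to be computed from the labels of $s$ and $t$ and a description of $F$.

Bodwin and Parter [4] gain one extra failure for $S\times S$ preservers by using a special tiebreaking scheme. Minimal preservers need not follow that scheme. We therefore prove a restoration lemma that does not depend on tiebreaking.

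**Lemma 11.** Let $F$ be a nonempty set of edges, and let $P$ be a shortest $s$–$t$ path in $G-F$. Then $P$ has a vertex $v$ such that, for each $z\in\{s,t\}$, at least one of the following holds:

* **(A)** for some $e\in F$, no shortest $z$–$v$ path in $G-(F\setminus\{e\})$ uses $e$;
* **(B)** $d_{G-F}(z,v)=d_G(z,v)$.

*Proof.* Write $d=d_{G-F}$. The vertex $s$ satisfies (A) for $z=s$. Let $a$ be the last vertex of $P$ that does so. If $a$ also satisfies (A) for $z=t$, we are done.

Otherwise $a\ne t$. Let $b$ be the next vertex of $P$, and fix any $e\in F$. Since $b$ fails (A) for $s$ and $a$ fails (A) for $t$, we can write $e=\{x,y\}=\{x',y'\}$ so that
$$d(s,x)+1+d(y,b)\le d(s,b)=d(s,a)+1,$$
$$d(t,x')+1+d(y',a)\le d(t,a)=d(t,b)+1.$$

If $x'=x$, then
$$d(s,t)\le d(s,x)+d(t,x)\le d(s,a)+d(t,b)=d(s,t)-1,$$
which is impossible. So $x'=y$ and $y'=x$. The triangle inequality now gives
$$d(s,x)+d(y,b)\le d(s,a)\le d(s,x)+d(x,a),$$
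$$d(t,y)+d(x,a)\le d(t,b)\le d(t,y)+d(y,b).$$
Hence $d(y,b)=d(x,a)<\infty$. Since $a$ and $b$ are adjacent in $G-F$, it follows that $|d(b,x)-d(b,y)|\le1$.

This holds for every $e\in F$. So $d(b,\cdot)$ increases by at most $1$ along every edge of $G$, which implies $d(b,\cdot)=d_G(b,\cdot)$. Thus $b$ satisfies (B) for both $s$ and $t$. ∎

We also use a theorem of Baswana, Choudhary and Roditty [2]: *every $n$-vertex digraph with a source $s$ has a subgraph with at most $2^fn$ edges that preserves reachability from $s$ after any $f$ edge failures.*

Apply it to the DAG of all shortest paths from $s$ in $G$, and let $K_s$ be the result with directions forgotten. Whenever $|F|\le f$ and $d_{G-F}(s,v)=d_G(s,v)$, the graph $K_s-F$ preserves this distance.

**Proof of Theorem 3.**

*Subset preservers.* Take a minimal $(f-1)$-FT $S\times V$ preserver, or a union of BFS trees if $f=1$. Add $K_s$ for every $s\in S$. By Theorem 1, the resulting graph $H$ has $O_f(\sigma^{1/f}n^{2-1/f})$ edges.

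Let $s,t\in S$ be connected in $G-F$. The case $F=\emptyset$ is clear. Otherwise take $v$ from Lemma 11, and let $z\in\{s,t\}$.

In case (A), the $(f-1)$-FT preserver contains a shortest $z$–$v$ path of $G-(F\setminus\{e\})$, and this path avoids $e$. In case (B), $K_z-F$ contains a shortest $z$–$v$ path. So $H-F$ preserves the distances from both $s$ and $t$ to $v$. It therefore preserves $d_{G-F}(s,t)$.

*Labels.* Let $H_s$ be the union of $K_s$ and a minimal $(f-1)$-FT $\{s\}\times V$ preserver. The label of $s$ consists of its name and the edge list of $H_s$, which takes $O_f(n^{2-1/f}\log n)$ bits. By the preceding argument,
$$d_{(H_s\cup H_t)-F}(s,t)=d_{G-F}(s,t).$$

*Spanners.* We use the standard clustering reduction, as in [3, 4]. Put each vertex into $S$ independently with probability $p$. Each vertex scans its neighbors in a fixed order and keeps the edges to them, stopping once it has seen $f+1$ neighbors in $S$. This keeps at most $(f+1)n/p$ edges in expectation.

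If an edge is not kept, each of its endpoints has $f+1$ kept edges to $S$. After $f$ failures, each surviving endpoint still has one such edge to a surviving source.

For the $+2$ spanner, add a minimal $f$-FT $S\times V$ preserver. Suppose a shortest path in $G-F$ contains an edge that was not kept. Route through a source adjacent to an endpoint of that edge, which adds at most $2$ to the length. By Jensen's inequality, the expected size is
$$O_f\bigl(n/p+p^{1/(f+1)}n^2\bigr).$$
Taking $p=n^{-(f+1)/(f+2)}$ gives $O_f(n^{2-1/(f+2)})$.

For the $+4$ spanner, add the $f$-FT $S\times S$ preserver instead. Consider a shortest path in $G-F$ that is not entirely kept. Let $x$ be the start of its first unkept edge, and let $x'$ be the end of its last unkept edge. Let $s$ and $s'$ be sources joined to $x$ and $x'$ by surviving kept edges.

Then $d_{G-F}(s,s')\le d_{G-F}(x,x')+2$, so routing from $x$ to $x'$ through $s$ and $s'$ adds at most $4$. The expected size is $O_f(n/p+p^{1/f}n^2)$. Taking $p=n^{-f/(f+1)}$ gives $O_f(n^{2-1/(f+1)})$. ∎

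## References

1. Y. Afek, A. Bremler-Barr, H. Kaplan, E. Cohen, M. Merritt. Restoration by path concatenation: fast recovery of MPLS paths. *Distributed Computing* 15:273–283, 2002.
2. S. Baswana, K. Choudhary, L. Roditty. Fault tolerant subgraph for single source reachability: generic and optimal. STOC 2016.
3. G. Bodwin, F. Grandoni, M. Parter, V. Vassilevska Williams. Preserving distances in very faulty graphs. ICALP 2017. arXiv:1703.10293.
4. G. Bodwin, M. Parter. Restorable shortest path tiebreaking for edge-faulty graphs. PODC 2021. arXiv:2102.10174.
5. G. Bodwin, L. Wang. Improved shortest path restoration lemmas for multiple edge failures: trade-offs between fault-tolerance and subpaths. arXiv:2309.07964.
6. Y. Cheng, Z. Jiang, K. Munagala, K. Wang. Group fairness in committee selection. arXiv:1905.04438.
7. M. Gupta, S. Khan. Multiple source dual fault tolerant BFS trees. ICALP 2017.
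8. Z. Jiang, K. Munagala, K. Wang. Approximately stable committee selection. STOC 2020. arXiv:1910.14008.
9. M. Parter. Dual failure resilient BFS structure. PODC 2015.
10. M. Parter, D. Peleg. Sparse fault-tolerant BFS trees. ESA 2013. arXiv:1302.5401.
11. M. Parter, A. Petruschka. Color fault-tolerant distance preservers: Õptimal size in conditionally Õptimal time. ICALP 2026. arXiv:2504.17868.
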